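# The converse of Rademacher's theorem in reflexive Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a separable reflexive Banach space and let $S\subset X\times X$ be analytic. We prove that exactly one of two things happens. Either some $C^1$ curve has $(\gamma,\gamma')\in S$ on a set of positive measure, or some Lipschitz map $f$ from $X$ into a space with the Radon–Nikodým property has no directional derivative $f'(x;u)$ with $(x,u)\in S$. It follows that the subsets of Gâteaux non-differentiability sets in $X$ are exactly the Preiss–Zajíček null sets, and that the Kolář–Maleva chain rule is sharp. The dichotomy and the description of non-differentiability sets both fail in $c_0$.

## 1. Introduction

All Banach spaces are real. A space $Y$ has the Radon–Nikodým property (RNP) if and only if every Lipschitz map $[0,1]\to Y$ is differentiable almost everywhere [BL, Chapter 5].

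For separable $X$, let $\mathcal L$ be the σ-ideal generated by the Gâteaux non-differentiability sets of Lipschitz maps from $X$ into RNP spaces [PZ]. It is the smallest σ-ideal for which Rademacher's theorem holds on $X$, and the chain rule of Maleva and Preiss [MP1] holds modulo $\mathcal L$. Kolář and Maleva [KM] extend that chain rule to pointwise Lipschitz maps. They work modulo the σ-ideal $\mathcal L_1$ generated by the Hadamard non-differentiability sets of RNP-valued Lipschitz maps defined on subsets of $X$, and they ask whether $\mathcal L_1=\mathcal L$. The underlying problem is to describe these ideals geometrically.

### Known results

A *$(v,\varepsilon)$-curve* is a map $\gamma$ from a compact interval to $X$ such that $\gamma(t)-tv$ is $\varepsilon$-Lipschitz. Following Preiss and Zajíček [PZ], let $\tilde{\mathcal A}(v)$ be the σ-ideal generated by the Borel sets $E$ for which there is $\varepsilon>0$ with $|\gamma^{-1}E|=0$ for all $(v,\varepsilon)$-curves. A set belongs to $\tilde{\mathcal C}$ if it is a union of sets $E_n\in\tilde{\mathcal A}(v_n)$ for some sequence $(v_n)$. It belongs to $\tilde{\mathcal A}$ if this holds for every sequence with dense span. By [PZ], [Du], [Z] and [KM, Lemma 4.3],
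$$\mathcal L\subset\mathcal L_1\subset\tilde{\mathcal A}\subset\tilde{\mathcal C}.\tag{1}$$
See [P] for further results in this direction. To my knowledge, $\mathcal L$ had not been determined for any infinite-dimensional space.

In $\mathbb R^n$ the following is known.

- Alberti, Csörnyei and Preiss [ACP] announced a description of non-differentiability sets by tangent fields. Combined with an announcement of Csörnyei and Jones, it says that every Lebesgue null set lies in the non-differentiability set of a Lipschitz map $\mathbb R^n\to\mathbb R^n$. Targets of smaller dimension do not suffice [PS].
- The analogue for singular measures is proved in [AM] and [DR].
- An unpublished theorem of Máthé, described in [MP2], says that a Borel set null on all curves in a cone has zero width for smaller cones.
- Gáspár [G] recently proved that null sets can be covered by generalized strips of small total width.

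### New results

Call $S\subset X\times X$ *curve-null* if $\{t:(\gamma(t),\gamma'(t))\in S\}$ is Lebesgue null for every $C^1$ curve $\gamma$ in $X$.

**Theorem A.** *Let $X$ be separable and reflexive, and let $S\subset X\times X$ be analytic. Then $S$ is curve-null if and only if there are a separable RNP space $Y$ and a Lipschitz map $f:X\to Y$ such that $f'(x;u)$ exists for no $(x,u)\in S$. If $X$ is a Hilbert space, one can take $Y=\ell_2$.*

The set of pairs at which $f'(x;u)$ fails to exist is Borel, so this describes all subsets of such sets.

**Corollary B.** *In every separable reflexive space,*
$$\mathcal L=\mathcal L_1=\tilde{\mathcal A}=\tilde{\mathcal C}.$$
*A set belongs to this ideal if and only if a single Lipschitz map into an RNP space is Gâteaux differentiable at none of its points.*

This answers the question of [KM] for reflexive spaces.

The chain rule of [KM] rests on the following notion. A set $M\subset X\times X$ is *dominating* if, for every Lipschitz map $g$ into $X$ from a subset of a separable Banach space, $(g(z),g'(z;w))\in M$ for $\mathcal L_1$-almost every $z$ and every $w$ for which the Hadamard derivative exists. By [KM, Theorem 2.7], if $f$ is Lipschitz and RNP-valued, then $D(f)=\{(x,u):f'(x;u)\text{ exists}\}$ is dominating. We obtain the converse.

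**Corollary C.** *For $X$ separable and reflexive and $M\subset X\times X$ Borel, the following are equivalent:*

1. *$M$ is dominating;*
2. *the complement of $M$ is curve-null;*
3. *$M\supset D(f)$ for some Lipschitz map $f$ from $X$ into an RNP space.*

Some hypothesis on $X$ is needed in Theorem A and Corollary B.

**Theorem D.** *There is a $G_\delta$ set $A\in\tilde{\mathcal A}(c_0)$ that contains a point of Fréchet differentiability of every Lipschitz map from $c_0$ into an RNP space. In particular, $\mathcal L(c_0)\ne\tilde{\mathcal A}(c_0)$.*

The method also gives a short proof of the finite-dimensional converse. This statement is due to Alberti–Csörnyei–Preiss and Csörnyei–Jones, but I know of no published proof for general $n$.

**Theorem E.** *For every Lebesgue null set $E\subset\mathbb R^n$ there is a Lipschitz map $\mathbb R^n\to\mathbb R^n$ that is differentiable at no point of $E$.*

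I do not settle whether $\mathcal L=\mathcal L_1$ in non-reflexive spaces.

**Plan and sources.** Section 2 passes from curves to open sets of small width. Section 3 constructs small functions whose derivatives point in directions fixed in advance. Sections 4 and 5 assemble these into non-differentiable maps. Width, width functions and gluing over nested open sets come from [ACP], as presented in [AM] and [MP2]. Proposition 3.2 uses the ideas of Blackwell approachability [B] and calibrated forecasting [FV]. The target in Section 5 is an interpolation space in the style of [DFJP], built over a variant of Rosenthal's stopping-time space.

**Notation.** Balls $B(x,r)$ are open, and $B_X$ is the closed unit ball. For open $G$ put $d_G=\min(1,\operatorname{dist}(\cdot,X\setminus G))$. Put
$$\operatorname{lip}(g,x)=\limsup_{y\to x}\frac{\|g(y)-g(x)\|}{\|y-x\|}.$$
If $\operatorname{lip}(g,x)\le L$ for every $x\in X$, then $g$ is $L$-Lipschitz. If $\|g\|\le d_G^2$, then $\operatorname{lip}(g,x)=0$ for $x\notin G$.

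## 2. Finding a curve in an analytic set

In this section $X$ is any separable Banach space. For open $G$, let $w_{v,\varepsilon}(G)$ be the supremum of $|\gamma^{-1}G|$ over all $(v,\varepsilon)$-curves on $[0,1]$. A set is *$(v,\varepsilon)$-thin* if it has open supersets with arbitrarily small $w_{v,\varepsilon}$. Let $\mathcal I$ be the σ-ideal on $X\times X$ generated by the sets $A\times B(v,\varepsilon)$ with $A$ being $(v,\varepsilon)$-thin.

**Theorem 2.1.** *An analytic set $S\subset X\times X$ is curve-null if and only if $S\in\mathcal I$.*

For a $C^1$ curve, the set $\{t:\gamma'(t)\in B(v,\varepsilon)\}$ is a countable union of intervals on which $\gamma$ is a $(v,\varepsilon)$-curve. Hence members of $\mathcal I$ are curve-null. We turn to the converse.

Write
$$S[v,\varepsilon]=\{x:(x,u)\in S\text{ for some }u\in B(v,\varepsilon)\}.$$
The *segment* $(a,v,r)$ is the map $t\mapsto a+tv$ on $[0,r]$. An *$\varepsilon$-perturbation* of it is a $(v,\varepsilon)$-curve $\gamma$ on $[0,r]$ with $\|\gamma(0)-a\|\le\varepsilon r$.

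For $0<\varepsilon<1$, the segment is *$\varepsilon$-full for $S$* if, for every $N\in\mathcal I$ and every open $G\supset(S\setminus N)[v,\varepsilon]$, some $\varepsilon$-perturbation satisfies $|\gamma^{-1}G|>(1-\varepsilon)r$. The next three lemmas apply to arbitrary sets.

**Lemma 2.2.** *If $S\notin\mathcal I$, then for every $\varepsilon\in(0,1)$ there are $\varepsilon$-full segments for $S$ with $r$ arbitrarily small.*

*Proof.* Suppose there is none with $r\le r_0=2^{-k_0}\le1$. Let $R=\{2^{-k}:k\ge k_0\}$, and let $Q=\{x_1,x_2,\dots\}$ be dense in $X$. After removing a member of $\mathcal I$ from $S$, we have for every $(a,v,r)\in Q\times Q\times R$ an open set $G_{a,v,r}\supset S[v,\varepsilon]$ in which no $\varepsilon$-perturbation of $(a,v,r)$ spends more time than $(1-\varepsilon)r$.

Fix $v\in Q$ and put $A=S[v,\varepsilon]$. We show that $A$ is $(v,\varepsilon/2)$-thin. Letting $v$ vary then gives $S\in\mathcal I$, a contradiction. Below, "curve" means $(v,\varepsilon/2)$-curve.

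Fix $r\in R$ and put $B_i=B(x_i,\varepsilon r/4)$. A curve on $[0,r]$ that meets $B_i$ starts within $3\varepsilon r/4$ of the compact set $\{x_i-tv:0\le t\le r\}$. So it is an $\varepsilon$-perturbation of $(a,v,r)$ for some $a$ in a finite subset of $Q$ depending only on $i$ and $r$. Let $O_i$ be the intersection of the corresponding sets $G_{a,v,r}$, and put
$$H_r=\bigcup_j\,(B_j\cap O_1\cap\dots\cap O_j).$$
This set is open and contains $A$. If $i$ is the least index such that $\gamma$ meets $B_i$, then $\gamma^{-1}H_r\subset\gamma^{-1}O_i$. Hence
$$|\gamma^{-1}H_r|\le(1-\varepsilon)r\quad\text{for every curve on an interval of length }r.\tag{2}$$

Let $\kappa=\min(r_0,(2\|v\|+2)^{-1})$. Given an open set $G\supset A$, put
$$G'=\{x\in G: x\in H_r\text{ for all }r\in R\text{ with }r\ge\kappa d_G(x)\}.$$
Then $G'$ is open and contains $A$.

Let $\gamma$ be a curve on $[0,1]$. Partition $\gamma^{-1}G\cap[0,1)$ into maximal half-open dyadic intervals $J$ of length at most $r_0$. Either $|J|=r_0$, or the parent of $J$ contains a time at which $\gamma\notin G$. In both cases $\kappa d_G\circ\gamma\le|J|$ on $J$, so $J\cap\gamma^{-1}G'\subset\gamma^{-1}H_{|J|}$. By (2),
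$$w_{v,\varepsilon/2}(G')\le(1-\varepsilon)\,w_{v,\varepsilon/2}(G).$$
Iterating from $G=X$ shows that $A$ is thin. ∎

**Lemma 2.3.** *Let $\varepsilon\in(0,1)$ and $r_0>0$. For every $(x,u)\in S$ outside a member of $\mathcal I$, some segment $(x,u,r)$ with $r<r_0$ is $\varepsilon$-full for $S$.*

*Proof.* Otherwise, for some $L>0$, the set $S'$ of exceptional pairs with $\|u\|\le L$ is not in $\mathcal I$. Put $\eta=\varepsilon/(L+4)$, and take an $\eta$-full segment $(a,v,r)$ for $S'$ with $r<r_0$.

During $[0,\eta r]$, every $\eta$-perturbation stays in the closed ball with centre $a$ and radius $\eta r(2+\|v\|)$. By fullness, the complement of this ball cannot contain $S'[v,\eta]$. So there is $(x,u)\in S'$ with $x$ in the ball and $\|u-v\|<\eta$.

Now $\|v\|\le L+1$, so every $\eta$-perturbation of $(a,v,r)$ is an $\varepsilon$-perturbation of $(x,u,r)$. Also $B(v,\eta)\subset B(u,\varepsilon)$. Thus $(x,u,r)$ is $\varepsilon$-full for $S$, contradicting $(x,u)\in S'$. ∎

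**Lemma 2.4.** *Let $0<\delta\le1/16$, $\varepsilon=\delta^2$ and $\varepsilon'\in(0,1)$. Suppose $(a,v,r)$ is $\varepsilon$-full for $S=\bigcup_nS_n$. Then there are a $C^1$ curve $p$ on $[0,r]$ and finitely many disjoint closed intervals $J_i\subset(0,r)$ such that:*

1. *$p$ has the same values and derivatives as $a+tv$ at $0$ and $r$, and $\|p'-v\|\le8\delta$;*
2. *$|J_i|\le\varepsilon r$ and $\sum|J_i|\ge(1-6\delta)r$;*
3. *for each $i$ there are $n$ and $(x_i,u_i)\in S_n$ such that $p'=u_i$ and $\|p-x_i\|\le\varepsilon r\|u_i\|$ on $J_i$, and the segment $p|_{J_i}$ is $\varepsilon'$-full for $S_n$.*

*Proof.* Consider the triples $(x,u,\rho)$ with $\|u-v\|<\varepsilon$ and $\rho<\varepsilon r$ such that, for some $n$, $(x,u)\in S_n$ and $(x,u,\rho)$ is $\varepsilon'/4$-full for $S_n$. Let $G$ be the union of the balls $B(x,\varepsilon\rho)$. By Lemma 2.3, $G\supset(S\setminus N)[v,\varepsilon]$ for some $N\in\mathcal I$. So there are an $\varepsilon$-perturbation $\gamma$ and a compact set
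$$C\subset\gamma^{-1}G\cap[\delta r,(1-\delta-\varepsilon)r],\qquad |C|\ge(1-4\delta)r.$$

Finitely many of the balls cover $\gamma(C)$. Choosing greedily from the left, we cover $C$ by finitely many non-overlapping intervals $[t_i,t_i+\rho_i]$, where $t_i\in C$, $(x_i,u_i,\rho_i)$ is one of our triples, and $\|\gamma(t_i)-x_i\|<\varepsilon\rho_i$. Put
$$J_i=[t_i+\delta\rho_i,\ t_i+(1-\delta)\rho_i],\qquad p(t)=x_i+(t-t_i)u_i\quad(t\in J_i).$$
Restricting perturbations shows that a subsegment of an $\varepsilon'/4$-full segment is $\varepsilon'$-full if it has at least half the length. This gives properties 2 and 3.

Put $p(0)=a$ and $p(r)=a+rv$. Then $\|p-\gamma\|\le3\varepsilon\rho_i$ on $J_i$, and $\|p-\gamma\|\le2\varepsilon r$ at $0$ and $r$. The gap between $J_i$ and $J_{i+1}$ has length at least $\delta(\rho_i+\rho_{i+1})$. An outer gap next to $J_i$ has length at least $\delta(r+\rho_i)$. So the difference quotient of $p$ across each gap is within $\varepsilon+3\varepsilon/\delta\le4\delta$ of $v$.

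Fill each gap with the cubic that matches the required values and derivatives. Its derivative is within $\frac32\cdot4\delta+2\varepsilon\le8\delta$ of $v$. ∎

*Proof of Theorem 2.1.* Let $S\notin\mathcal I$ be analytic, say $S=\Theta(\mathbb N^{\mathbb N})$ with $\Theta$ continuous. For a finite sequence $\tau$, let $S_\tau$ be the image of the cylinder determined by $\tau$. Put $\delta_k=2^{-k-5}$.

By Lemma 2.2 there is a $\delta_0^2$-full segment $\gamma_0$ for $S$. Apply Lemma 2.4 repeatedly, using $S_\tau=\bigcup_nS_{\tau n}$. We obtain $C^1$ curves $\gamma_k$ and decreasing sets $C_k$, each a finite disjoint union of closed intervals. Each interval of $C_k$ has a label $\tau\in\mathbb N^k$ extending the label of its parent, and on that interval $\gamma_k$ is a $\delta_k^2$-full segment for $S_\tau$.

Since $\|\gamma_{k+1}'-\gamma_k'\|\le8\delta_k$, the curves converge in $C^1$ to a curve $\gamma$. Since $|C_{k+1}|\ge(1-6\delta_k)|C_k|$, the set $C=\bigcap C_k$ has positive measure.

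Each $t\in C$ determines a sequence $\tau\in\mathbb N^{\mathbb N}$. By properties 2 and 3, the distance from $(\gamma_k(t),\gamma_k'(t))$ to $S_{\tau|k}$ tends to $0$. Continuity of $\Theta$ gives $(\gamma(t),\gamma'(t))=\Theta(\tau)\in S$. So $S$ is not curve-null. ∎

## 3. Small functions with prescribed derivatives

In Sections 3–6, $X$ is separable and reflexive. We use two known facts.

**(F1)** Such a space has an equivalent norm whose square is $C^1$. Hence every open cover of an open set $G$ has a subordinate countable partition of unity $(\chi_\alpha)$ by Lipschitz $C^1$ functions, locally finite in $G$. Given a continuous $\rho>0$ on $G$, we may refine the cover so that $\rho$ is bounded away from zero on each support. Then
$$\sum_\alpha(\chi_\alpha+\|\chi_\alpha'\|)\,\eta_\alpha\le\rho\quad\text{on }G$$
for all sufficiently small constants $\eta_\alpha>0$.

**(F2)** There is $C_X\ge1$ such that every real $L$-Lipschitz function on $X$ is a uniform limit of $C_XL$-Lipschitz $C^1$ functions. This holds in every space with separable dual [HJ].

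Let $Z=L(X,\mathbb R^m)$, with $\mathbb R^m$ Euclidean, and let $K\subset B_Z$ be non-empty, closed and convex. Say that $A\subset X$ *admits* $K$ if for every $\eta>0$ there is a $1$-Lipschitz map $\varphi:X\to\mathbb R^m$ with $|\varphi|\le\eta$ that is $C^1$, with $\varphi'\in K$, on some open set containing $A$.

**Lemma 3.1.** *A non-empty $(v,\varepsilon)$-thin set $A$ admits $\{\xi\in B_{X^*}:\xi(v)\ge c\}$ for some $c>0$.*

*Proof.* Note that $v\neq0$. Take an open set $G\supset A$ with $w=w_{v,\varepsilon}(G)\le1/2$. Define
$$\varphi_0(x)=\sup\{|\gamma^{-1}G|-\tfrac12|I|-s\},$$
where $s\ge0$ and $\gamma:I\to X$ is a $(v,\varepsilon)$-curve ending at $x+sv$. The interval $I$ may be a point. Since $|\gamma^{-1}G|\le w(|I|+1)$, we have $0\le\varphi_0\le w$.

Given $y$, we may extend a competitor for $x$ linearly to $y+(s+t)v$ in time $t=\|y-x\|/\varepsilon$. This shows that $\varphi_0$ is $L$-Lipschitz with $L=3/(2\varepsilon)$.

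If $t>0$ and $[x,x+tv]\subset G$, then $\varphi_0(x+tv)\ge\varphi_0(x)+t/2$. Indeed, when $s\ge t$ replace $s$ by $s-t$, and when $s<t$ extend the curve with velocity $v$ to $x+tv$.

For $r>0$, choose by (F2) a function $q$ with $|q-\varphi_0|\le r/8$, and put $q_r(x)=r^{-1}\int_0^rq(x+tv)\,dt$. Then $q_r$ is $C^1$ and $C_XL$-Lipschitz, and $q_r\to\varphi_0$ uniformly as $r\to0$. Moreover $q_r'(x)v\ge1/4$ whenever $[x,x+rv]\subset G$.

By (F1), choose a partition of unity on $G$ and functions $q_\alpha=q_{r_\alpha}$ such that $q_\alpha'v\ge1/4$ on $\operatorname{supp}\chi_\alpha$ and
$$\sum(\chi_\alpha+\|\chi_\alpha'\|)\,\|q_\alpha-\varphi_0\|_\infty\le\min\big(w,\ d_G^2,\ 1/(8\|v\|)\big).$$
Put $\varphi=\varphi_0+\sum\chi_\alpha(q_\alpha-\varphi_0)$. Then $|\varphi|\le2w$ and $\operatorname{lip}(\varphi,\cdot)\le C_XL+1$ everywhere. On $G$, the function $\varphi=\sum\chi_\alpha q_\alpha$ is $C^1$ and $\varphi'v\ge1/8$. Divide by $C_XL+1$, and recall that $w$ can be arbitrarily small. ∎

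The derivative of such a $\varphi$ may lie anywhere in $K$, and we cannot control where. The next result replaces $\varphi$ by a family of functions, each of which has derivative close to a non-negative multiple of one fixed element of $K$.

**Proposition 3.2.** *Suppose $A$ admits $K$. Let $G\supset A$ be open, let $\mathcal U$ be a cover of $G$ by open subsets, let $\rho:G\to(0,\infty)$ be continuous, and let $\varepsilon>0$. Then there are a countable set $\Sigma$, elements $\xi_s\in K$ $(s\in\Sigma)$, maps*
$$h:X\to\ell_1(\Sigma;\mathbb R^m),\qquad \nu:X\to\ell_1(\Sigma),\quad\nu\ge0,$$
*and an open set $G'$ with $A\subset G'\subset G$, such that:*

- **(a)** *for each $s$, the functions $h_s$ and $\nu_s$ vanish outside some $U_s\in\mathcal U$, and $\|h\|_1\le\rho$ on $G$;*
- **(b)** *$\|\nu\|_1\le1$ everywhere, while on $G'$ we have $\|\nu\|_1\ge1/2$, $\nu$ is continuous, and $h$ is $C^1$;*
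- **(c)** *$\operatorname{lip}(h-\Lambda_x,x)\le\varepsilon$ for every $x\in X$, where $\Lambda_xu=(\nu_s(x)\,\xi_su)_s$.*

*Proof.* We first treat $\mathcal U=\{G\}$, with $\Sigma=\{1,2,\dots\}$ and $(\xi_i)$ dense in $K$. Put $\delta=\min(\varepsilon/7,1/4)$.

*Step 1: a potential for the error.* Take an equivalent norm $|\cdot|\ge\|\cdot\|$ on the reflexive space $Z$ whose square is $C^1$. On $\ell_1(Z)$ define
$$\Psi(e)=\sum_i\psi_i(e_i),\qquad\psi_i(z)=(|z|^2+4^{-i}\delta^2)^{1/2}.$$
Then $\Psi$ is convex, $\Psi(e)\ge\|e\|_1$ and $\Psi(0)=\delta$. For a finitely supported probability vector $p$ and $\xi\in K$, write $[p,\xi]=(p_i(\xi-\xi_i))_i$. This has norm at most $2$.

Call $r\in(0,\delta]$ *safe for $e$* if there is a $p$ such that
$$\Psi(e'+t[p,\xi])\le\Psi(e')+\delta t\quad\text{whenever }\|e'-e\|_1\le r,\ 0\le t\le r,\ \xi\in K.\tag{3}$$

Every $e$ has a safe radius. To see this, put $\lambda_i(\xi)=\psi_i'(e_i)(\xi-\xi_i)$. The functionals $\psi_i'(e_i)$ are uniformly bounded and $(\xi_i)$ is dense. So the weakly open sets $\{\lambda_i<\delta/2\}$ cover the weakly compact set $K$. Take a finite subcover, indexed by $I$. The convex set $\{(\lambda_i(\xi))_{i\in I}:\xi\in K\}$ misses $[\delta/2,\infty)^I$. Separation gives a probability vector $p$ on $I$ with $\sum p_i\lambda_i\le\delta/2$ on $K$. Continuity of the finitely many $\psi_i'$, $i\in I$, now gives (3) for small $r$.

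Let $\theta(e)$ be a safe radius that is at least half the supremum of all safe radii. If $r$ is safe for $e$, then $r/2$ is safe for every point within $r/2$ of $e$. So $\theta$ is locally bounded away from zero.

*Step 2: iteration.* We construct open sets $G=G_0\supset G_1\supset\dots\supset A$, maps $h^n,\nu^n$ on $X$, and maps $e^n:G_n\to\ell_1(Z)$. All three maps are zero for $n=0$. On $G_n$, the maps $\nu^n$ and $e^n$ will be continuous and $h^n$ will be $C^1$. Put $m_n=\|\nu^n\|_1$.

Cover $G_n$ by $\{x\in G_n:m_n(x)>1/2\}$ and by the sets
$$V_z=\{x\in G_n: m_n(x)<\tfrac12+2^{-n-2},\ \|e^n(x)-e^n(z)\|_1<\min(\theta(e^n(z)),2^{-n})\},$$
where $z\in G_n$ and $m_n(z)\le1/2$. Take a subordinate partition of unity $(\chi_\alpha)$. If $\chi_\alpha$ is assigned to $V_z$, put $t_\alpha=\theta(e^n(z))$ and let $p^\alpha$ witness (3). Otherwise put $t_\alpha=0$ and take any $p^\alpha$.

Since $A$ admits $K$, there are $1$-Lipschitz maps $\varphi_\alpha$, of class $C^1$ with $\varphi_\alpha'\in K$ on open sets $O_\alpha\supset A$, such that
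$$\sum(\chi_\alpha+\|\chi_\alpha'\|)\|\varphi_\alpha\|_\infty\le2^{-n-1}\min(\delta,\rho,d_{G_n}^2)\quad\text{on }G_n.\tag{4}$$
The set $G_{n+1}=G_n\setminus\bigcup_\alpha(\operatorname{supp}\chi_\alpha\setminus O_\alpha)$ contains $A$, and it is open by local finiteness. Put
$$h^{n+1}=h^n+\sum_\alpha\chi_\alpha t_\alpha(p_i^\alpha\varphi_\alpha)_i,\qquad\nu^{n+1}=\nu^n+\sum_\alpha\chi_\alpha t_\alpha p^\alpha,$$
$$e^{n+1}=e^n+\sum_\alpha\chi_\alpha t_\alpha[p^\alpha,\varphi_\alpha']\quad\text{on }G_{n+1}.$$

The mass $m_n$ increases only where it is below $3/4$, and then by at most $\delta$. Hence $m_n\le1$. By convexity and (3),
$$\Psi(e^{n+1})\le\Psi(e^n)+\delta(m_{n+1}-m_n).$$
Thus $\|e^n\|_1\le2\delta$. Differentiating $h^n$ and using (4), we get
$$\|(h^n)'(x)-(\nu_i^n(x)\xi_i)_i\|\le\|e^n(x)\|_1+\delta\le3\delta\qquad(x\in G_n).\tag{5}$$

*Step 3: the limit.* Put $h=\lim h^n$ and $\nu=\lim\nu^n$. By (4), $\|h\|_1\le\min(\rho,d_G^2)$ on $G$. This gives (a), and also (c) outside $G$.

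Let $x\in G_n\setminus G_{n+1}$. Then
$$\operatorname{lip}(h^{n+1}-h^n,x)\le2\delta,\qquad\operatorname{lip}(h-h^{n+1},x)=0,\qquad\|\nu(x)-\nu^n(x)\|_1\le\delta.$$
Together with (5), this gives (c) at $x$ with bound $6\delta$.

Now let $x\in\bigcap G_n$. We claim that $m_n(x)>1/2$ for some $n$. Suppose not. Since $\|e^{n+1}(x)-e^n(x)\|_1\le2(m_{n+1}(x)-m_n(x))$, the sequence $e^n(x)$ converges. At step $n$, every $\alpha$ with $\chi_\alpha(x)>0$ has $t_\alpha=\theta(e)$ for some $e$ within $2^{-n}$ of $e^n(x)$. These numbers are bounded away from zero for large $n$. So $m_n(x)\to\infty$, a contradiction.

By the claim, for some $N$ there is an open neighbourhood $V\subset G_N$ of $x$ on which $m_N>\frac12+2^{-N-2}$. No later step changes anything on $V$, so $h=h^N$ and $\nu=\nu^N$ there. Thus (5) gives (c) at $x$. Let $G'$ be the union of these neighbourhoods. Then (b) holds.

*Step 4: localization.* For general $\mathcal U$, take a subordinate partition of unity $(\chi_\beta)$. Decrease $\rho$ so that $\rho\sum\|\chi_\beta'\|\le\delta$, and carry out Steps 1–3. For $s=(\beta,i)$ use $\chi_\beta h_i$, $\chi_\beta\nu_i$ and $\xi_i$. The norms $\|h\|_1$ and $\|\nu\|_1$ are unchanged, and the bound in (c) increases by at most $\delta$. ∎

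### Reduction of Theorem A

Suppose $f$ is Lipschitz and RNP-valued, and $\gamma$ is a $C^1$ curve. Then $f\circ\gamma$ is differentiable almost everywhere, and at every such time $f'(\gamma(t);\gamma'(t))$ exists. This proves the "if" part.

For the converse, note that a $(v,\varepsilon)$-thin set is $(v',\varepsilon-\|v-v'\|)$-thin for every $v'\in B(v,\varepsilon)$. By Theorem 2.1, Lemma 3.1 and the Lindelöf property, an analytic curve-null set is covered by countably many non-empty products $A\times U$ with the following property:

> **(∗)** $A$ admits a set $K\subset B_{X^*}$, and there is $c>0$ such that $\xi(u)\ge c$ for all $\xi\in K$ and $u\in U$.

If $f_j:X\to Y_j$ are $1$-Lipschitz and vanish at $0$, then $f=(2^{-j}f_j)_j$ is Lipschitz into the $\ell_2$-sum of the $Y_j$, and $D(f)\subset\bigcap D(f_j)$. Such sums preserve the RNP. So it suffices to treat one product satisfying (∗).

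## 4. Hilbert spaces

Let $H$ be a separable Hilbert space, $H'$ a Hilbert space, and $W_k:H\to H'$ linear contractions. Put $V_k(T)=(I-TT^*)W_k-T$. Given operators $0\le B_k\le I$ on $H$, define
$$T_0=0,\qquad T_k=T_{k-1}+V_k(T_{k-1})B_k.\tag{6}$$

Every $T_k$ is a contraction. Indeed, suppose $T=T_{k-1}$ is one. For $y\in H'$ put $z=T^*y$ and $z'=W_k^*(I-TT^*)y$. Then $\|z\|^2+\|z'\|^2\le\|y\|^2$ and $T_k^*y=(I-B_k)z+B_kz'$. Since $(I-B_k)^2+B_k^2\le I$, we get $\|T_k^*y\|\le\|y\|$.

**Lemma 4.1.** *Suppose $A\subset H$ admits $K\subset L(H,\mathbb R^m)$. There is a Lipschitz map $f:H\to H'$ with the following property. For every $x\in A$ there are operators $B_k$, each of the form*
$$\sum_s\nu_s\,\xi_s^*\xi_s,\qquad\xi_s\in K,\quad\nu_s\ge0,\quad\tfrac12\le\sum_s\nu_s\le1,$$
*such that, with $T_k$ given by (6), the sequence $T_ku$ converges whenever $f'(x;u)$ exists.*

*Proof.* We construct decreasing open sets $G_k\supset A$, maps $f_k:H\to H'$, and contractions $T_k(x)$ for $x\in H$. On $G_k$, the map $f_k$ will be $C^1$ and $T_k(\cdot)$ will be norm continuous. Start with $G_0=H$, $f_0=0$ and $T_0=0$.

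Once $f_k$ is defined, let $r_k(x)$ be the supremum of the radii $r\in[0,2^{-k}]$ such that $B(x,r)\subset G_k$ and $f_k'$ oscillates by at most $2^{-k}$ on $B(x,r)$. The function $r_k$ is $1$-Lipschitz, and it is positive exactly on $G_k$.

At step $k$, apply Proposition 3.2 with $G=G_{k-1}$, $\varepsilon=2^{-k}$ and $\rho=2^{-k}\min_{i<k}r_i$. Use a cover on whose members $V_k(T_{k-1}(\cdot))$ oscillates by at most $2^{-k}$. Let $R_s$ be one of its values on $U_s$, so that $\|R_s\|\le2$. Put
$$G_k=G',\qquad f_k=f_{k-1}+\sum_sR_s\xi_s^*h_s,\qquad B_k(x)=\sum_s\nu_s(x)\xi_s^*\xi_s,$$
and define $T_k(x)$ by (6). By (a) and (c), for every $x\in H$,
$$\operatorname{lip}\big(f_k-f_{k-1}-(T_k(x)-T_{k-1}(x)),\,x\big)\le3\cdot2^{-k}.\tag{7}$$

Thus every $f_k$ is $4$-Lipschitz. The $f_k$ converge uniformly to a map $f$, and $\|f-f_k\|\le2^{1-k}r_k$ pointwise. For $x\in A$, $\|u\|=1$ and $r=r_k(x)$, it follows that
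$$\|f(x+ru)-f(x)-rf_k'(x)u\|\le7\cdot2^{-k}r.$$
So $f_k'(x)u$ converges if $f'(x;u)$ exists. By (7), $f_k'(x)-T_k(x)$ converges in norm, and the lemma follows. ∎

*Proof of Theorem A for Hilbert spaces.* Assume (∗). Take $H'=\ell_2(H)$, and let $W_k$ be the inclusion of the $k$-th summand. By induction, the range of $T_{k-1}$ lies in the first $k-1$ summands. So the $k$-th component of $(T_k-T_{k-1})u$ is $B_ku$. For $x\in A$ and $u\in U$ we have $\langle B_ku,u\rangle\ge c^2/2$. Hence $T_ku$ diverges, and $f'(x;u)$ does not exist. ∎

## 5. Reflexive spaces

Assume (∗). We build the target space together with the map.

### The map

Start with $G_0=X$. For $l=1,2,\dots$, apply Proposition 3.2 with $G=G_{l-1}$ and $\rho=\varepsilon=4^{-l}$. Call the resulting objects $\Sigma_l,h^l,\nu^l,G_l$. At step $l$, use a cover on whose members $(\nu^1,\dots,\nu^{l-1})$ oscillates by at most $2^{-l}$ in the $\ell_1$ norm.

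Let $\Sigma$ be the disjoint union of the $\Sigma_l$. For $s\in\Sigma_l$, call $l(s)=l$ its *level*, and pick $x_s\in U_s$. Put
$$F=(h^l)_l:X\to\ell_1(\Sigma),\qquad\nu=(\nu^l)_l:X\to[0,1]^\Sigma.$$
Let $\Omega$ be the closure of $\nu(X)$ in the product topology. It is compact and metrizable. By Fatou's lemma, every $\omega\in\Omega$ satisfies $\sum_{s\in\Sigma_l}\omega_s\le1$ for all $l$, and
$$\omega_s>0\ \Longrightarrow\ \sum_{l(s')<l(s)}|\omega_{s'}-\nu_{s'}(x_s)|\le2^{-l(s)}.\tag{8}$$

### The target

For $t$ in the space $c_{00}(\Sigma)$ of finitely supported families, put
$$N_0(t)=\max\Big(\|t\|_\infty,\ \sup_{\omega\in\Omega}\sum_s|t_s|\omega_s\Big),$$
$$N_1(t)=\sup_{\omega\in\Omega}\Big\|\sum_st_s\omega_s\xi_s\Big\|,\qquad N_2(t)=\sup_s2^{-l(s)}|t_s|.$$
Note that $N_1,N_2\le N_0$. For $j\ge0$ define
$$|y|_j=\sup\{\langle t,y\rangle: N_0(t)\le4^j,\ N_1(t)\le1,\ N_2(t)\le1\}.$$
Then $|y|_0=\sup\{\langle t,y\rangle:N_0(t)\le1\}$ and $|y|_0\le|y|_j\le4^j|y|_0$.

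Let $Y_0$ be the completion of $c_{00}(\Sigma)$ in $|\cdot|_0$. The unit vectors form a $1$-unconditional basis of $Y_0$. We have $|y|_0\le\|y\|_1$, with equality when $y$ is supported on one level.

Let $P_n$ be the projection onto the levels $\le n$, and put $Q_n=I-P_n$. Then $P_nY_0$ is isomorphic to $\ell_1(\Sigma_1\cup\dots\cup\Sigma_n)$, so it has the RNP. Also $|Q_ny|_0\to0$ for every $y\in Y_0$. Define
$$Y=\Big\{y\in Y_0:\ \|y\|_Y=\sum_{j\ge0}2^{-j}|y|_j<\infty\Big\}.$$
This is the diagonal of an $\ell_1$-sum of renormings of $Y_0$, so it is a separable Banach space.

If $N_1(t),N_2(t)\le1$, then (c) gives
$$\operatorname{lip}(\langle t,F\rangle,x)\le1+\sum_l2^l4^{-l}=2\quad\text{for every }x.$$
Hence $|F(x)-F(x')|_j\le2\|x-x'\|$ for all $j$. So $f=F-F(0)$ is a $4$-Lipschitz map into $Y$.

Suppose $y=f'(x;u)$ exists for some $(x,u)\in A\times U$. By (b), (c) and (∗), the level-$l$ part of $y$ has $\ell_1$ norm at least $c/2-4^{-l}\|u\|$. This contradicts $|Q_ny|_0\to0$. The next proposition therefore completes the proof of Theorem A.

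**Proposition 5.1.** *$Y$ has the RNP.*

*Proof.* The dyadic difference quotients of a Lipschitz map $[0,1]\to Y$ form a uniformly bounded martingale $(M_k)$. We regard it as defined on $\Delta=\{0,1\}^{\mathbb N}$, with $M_k$ depending on the first $k$ digits. It suffices to prove convergence in $L^1(Y)$, because the map is then an indefinite Bochner integral.

The numbers $\mathbb E|M_k|_j$ increase with $k$ to a limit $a_j$. By monotone convergence, $\sum2^{-j}a_j<\infty$. We claim that for every $j$ there is an $n$ with
$$\sup_k\mathbb E|Q_nM_k|_0\le25\cdot2^{-j}a_j.\tag{9}$$

Assume this for the moment. The right side tends to zero as $j\to\infty$, and each martingale $(P_nM_k)_k$ converges in $L^1(Y_0)$. So $(M_k)$ is Cauchy in $L^1(Y_0)$, and hence in mean for each norm $|\cdot|_j$. Since $\mathbb E|M_k-M_{k'}|_j\le2a_j$, dominated convergence shows that $(M_k)$ is Cauchy in $L^1(Y)$.

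To prove (9), fix $j$ and write $a=a_j$, $\sigma=2^{-j}$. We may assume $a>0$.

*Step 1: an integral representation.* A *test* is a locally constant map $t:\Delta\to c_{00}(\Sigma)$. Put $N_i(t)=\max_{p\in\Delta}N_i(t(p))$. If $t$ depends only on the first $k$ digits, put $\Phi(t)=\mathbb E\langle t,M_k\rangle$. The martingale property makes $\Phi$ a well-defined linear functional, and
$$|\Phi(t)|\le a\big(N_1(t)+N_2(t)+\sigma^2N_0(t)\big).$$

Here $N_1(t)$ is the norm of $\hat t(p,\omega)=\sum_st_s(p)\omega_s\xi_s$ in $C(\Delta\times\Omega;X^*)$. By Singer's representation theorem, the dual of this space consists of the regular $X^{**}$-valued measures of bounded variation. Since $X$ is reflexive, each of these has a Bochner density with values in $X$ with respect to its variation [DU]. The Hahn–Banach theorem therefore gives a positive measure $\mu$ on $\Delta\times\Omega$ of mass at most $a$, and a measurable map $u$ into $B_X$, such that for all tests
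$$\Big|\Phi(t)-\int\langle\hat t,u\rangle\,d\mu\Big|\le a\big(N_2(t)+\sigma^2N_0(t)\big).$$

Choose $k$ and a continuous map $u_0:\Delta\times\Omega\to B_X$, depending on $p$ only through its first $k$ digits, with $\int\|u-u_0\|\,d\mu\le a\sigma^2$. Put
$$b_s(p)=\xi_s\big(u_0(p,\nu(x_s))\big)\in[-1,1].$$
Choose $n$ so large that $2^{-n}\le\sigma^2$, that $\mathbb E|Q_nM_k|_0\le a\sigma^2$, and that
$$\|u_0(p,\omega)-u_0(p,\nu(x_s))\|\le\sigma^2\quad\text{whenever }l(s)>n\text{ and }\omega_s>0.$$
The last requirement can be met by (8) and the uniform continuity of $u_0$.

Let $\mathcal T$ be the set of tests supported on levels $>n$ with $N_0(t)\le1$. These tests may depend on any number of digits. The estimates above give
$$\Big|\Phi(t)-\int\sum_st_s(p)b_s(p)\omega_s\,d\mu\Big|\le4a\sigma^2\qquad(t\in\mathcal T).\tag{10}$$

Put
$$\mathcal S(p)=\{s:l(s)>n,\ |b_s(p)|>\sigma\},\qquad R(p,\omega)=\min\Big(1,\sum_{s\in\mathcal S(p)}\omega_s\Big).$$
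The integrand in (10) has absolute value at most $\sigma+R$. Hence
$$|\Phi(t)|\le5a\sigma+\int R\,d\mu\qquad(t\in\mathcal T).\tag{11}$$

*Step 2: a stopped test.* We bound $\int R\,d\mu$ using tests that depend only on the first $k$ digits. Put
$$\mathcal S'(p)=\Big\{s\in\mathcal S(p):\sum_{s'\in\mathcal S(p),\ l(s')<l(s)}\nu_{s'}(x_s)\le2\Big\}.$$

Fix $(p,\omega)$, and let $c_l$ be the sum of $\omega_s$ over those $s\in\mathcal S(p)$ of level below $l$. The sequence $c_l$ starts at $0$ and has increments at most $1$. Let $s\in\mathcal S(p)$ have level $l$ and $\omega_s>0$. By (8), $s\in\mathcal S'(p)$ if $c_l\le1$, and $s\notin\mathcal S'(p)$ if $c_l>3$. Consequently
$$R(p,\omega)\le\sum_{s\in\mathcal S'(p)}\omega_s\le4.$$

For a finite set $\Sigma'\subset\Sigma$, put $t_s(p)=\frac14\operatorname{sign}b_s(p)$ if $s\in\mathcal S'(p)\cap\Sigma'$, and $t_s(p)=0$ otherwise. Then $t\in\mathcal T$, and $t$ depends only on the first $k$ digits. So
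$$|\Phi(t)|\le\mathbb E|Q_nM_k|_0\le a\sigma^2.$$
Apply (10) and let $\Sigma'$ increase to $\Sigma$. This gives $\frac\sigma4\int R\,d\mu\le5a\sigma^2$.

By (11), $|\Phi(t)|\le25a\sigma$ for every $t\in\mathcal T$. For any $k'$, take the supremum over the tests in $\mathcal T$ that depend on the first $k'$ digits. This yields $\mathbb E|Q_nM_{k'}|_0\le25a\sigma$, which is (9). ∎

## 6. Proofs of the corollaries

*Proof of Corollary B.* Let $E\in\tilde{\mathcal C}$. Then $E\subset\bigcup E_n$, where each $E_n$ is Borel and null on all $(v_n,\varepsilon_n)$-curves for some $v_n$ and $\varepsilon_n>0$. The Borel set $S=\bigcup E_n\times\{v_n\}$ is curve-null, because a $C^1$ curve is a $(v_n,\varepsilon_n)$-curve near any time at which its derivative equals $v_n$. Theorem A gives a map that is Gâteaux differentiable at no point of $E$. So $\tilde{\mathcal C}\subset\mathcal L$, and (1) gives the rest. ∎

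*Proof of Corollary C.* For 1⇒2, test with $C^1$ curves and use that sets in $\mathcal L_1(\mathbb R)$ are Lebesgue null. The implication 2⇒3 is Theorem A, and 3⇒1 is [KM, Theorem 2.7]. ∎

## 7. The counterexample in $c_0$

Let $\Gamma$ be the Fréchet space of continuous maps $[0,1]^{\mathbb N}\to c_0$ with continuous partial derivatives. Its topology is uniform convergence of the maps and of each partial derivative. A Borel set is *$\Gamma$-null* if its preimage has product measure zero for residually many $\gamma\in\Gamma$. Lindenstrauss and Preiss [LP] proved that every Lipschitz map from $c_0$ into an RNP space is Fréchet differentiable outside a $\Gamma$-null set.

*Proof of Theorem D.* Index the coordinates by $0,1,2,\dots$. For $n\ge1$ put
$$s_n(t)=\operatorname{dist}(t,2^{-n}\mathbb Z),\qquad U_n=\{y:|y_n-s_n(y_0)|<4^{-n}\},$$
and let $A=\bigcap_N\bigcup_{n\ge N}U_n$.

Let $v\in c_0$ have $v_0\neq0$, put $\varepsilon=|v_0|/4$, and let $\gamma$ be a $(v,\varepsilon)$-curve on $[0,1]$. Its coordinate $\gamma_0$ is monotone, with speed between $3\varepsilon$ and $5\varepsilon$. For $n$ so large that $|v_n|\le\varepsilon$, the coordinate $\gamma_n$ is $2\varepsilon$-Lipschitz. So $[0,1]$ splits into $O(2^n)$ intervals on which $\gamma_n-s_n\circ\gamma_0$ is monotone with speed at least $\varepsilon$. Hence $w_{v,\varepsilon}(U_n)=O(2^{-n})$, and $A$ is $(v,\varepsilon)$-thin. Every sequence with dense span contains such a $v$, so $A\in\tilde{\mathcal A}$.

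The bi-Lipschitz bijection $J(x)=x+\sum_{n\ge1}s_n(x_0)e_n$ of $c_0$ maps
$$E=\{x:|x_n|<4^{-n}\text{ for infinitely many }n\}$$
onto $A$. For each $N$, the set of $\gamma\in\Gamma$ with $\max|\gamma_n|<4^{-n}$ for some $n\ge N$ is open. It is also dense, because the coordinate truncations of any $\gamma$ converge to it in $\Gamma$. Thus the complement of $E$ is $\Gamma$-null. Each hyperplane $\{x_0=q\}$ is $\Gamma$-null too, by [LP] applied to $|x_0-q|$.

Let $f:c_0\to Y$ be Lipschitz, where $Y$ has the RNP. By the above, there is $x\in E$, with $x_0$ not a dyadic rational, at which $f\circ J$ has a Fréchet derivative $T$. The space $Y$ contains no copy of $c_0$, so $\sum Te_n$ converges unconditionally by the Bessaga–Pełczyński theorem. Hence
$$\sup_{|a_n|\le1}\Big\|\sum_{n>N}a_nTe_n\Big\|\to0\qquad(N\to\infty).$$
Each $s_n$ is $1$-Lipschitz and is affine near $x_0$. With $y=J(x)\in A$, we obtain
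$$\begin{aligned}f(y+z)-f(y)&=Tz-\sum_n\big(s_n(x_0+z_0)-s_n(x_0)\big)Te_n+o(\|z\|)\\&=Tz-z_0\sum_ns_n'(x_0)Te_n+o(\|z\|).\end{aligned}$$
So $f$ is Fréchet differentiable at $y$. Countably many maps can be combined in an $\ell_2$-sum, and therefore $A\notin\mathcal L$. ∎

## 8. Lebesgue null sets

The next lemma combines a Rubio de Francia iteration with Lipschitz truncation. In this section, constants depend only on $n$, and $|\cdot|$ on matrices is the operator norm.

**Lemma 8.1.** *There is $c>0$ such that every null set $E\subset\mathbb R^n$ admits $K=\{\xi\in\mathbb R^{n\times n}:|\xi|\le1,\ \operatorname{tr}\xi\ge c\}$.*

*Proof.* Put $p=2n$. For $g\in L^p$, let $\psi_g\in W^{2,p}$ solve $\Delta\psi_g-\psi_g=g$. The Calderón–Zygmund and Morrey inequalities give
$$\|\psi_g\|_{W^{2,p}}+\|\psi_g\|_{C^1}\le C\|g\|_p.$$
Let $M$ be the uncentred maximal operator. Fix $\kappa\in(0,1)$ so that $g\mapsto\kappa M|D^2\psi_g|$ is $\frac12$-Lipschitz on $L^p$. For an open set $O\supset E$ of finite measure, the contraction principle gives $g$ with
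$$g=(2n+1)\mathbf 1_O+\kappa M|D^2\psi_g|,\qquad\|g\|_p\le C|O|^{1/p}.$$

Put $b=\nabla\psi_g$, so that $\operatorname{div}b=g+\psi_g$. Given $\eta>0$, take $|O|$ so small that $|b|\le\eta$ and $|\psi_g|\le\kappa/2$. Then $|Db|\ge2$ almost everywhere on $O$. So the open set $G=\{M|Db|>1\}$, which has finite measure, contains $O$. Almost everywhere on $G$,
$$\operatorname{div}b\ge\tfrac\kappa2M|Db|\ge\tfrac\kappa2\max(1,|Db|).\tag{12}$$

Let $d=\operatorname{dist}(\cdot,\mathbb R^n\setminus G)$. Take a regularized distance $r$, smooth on $G$, with $d/C\le r\le d/2$ and $|\nabla r|\le\kappa/4$. With a standard mollifier $\beta$ supported in the unit ball, put
$$\varphi(x)=\int b(x+r(x)z)\beta(z)\,dz.$$
The map $\varphi$ is continuous, satisfies $|\varphi|\le\eta$, and equals $b$ off $G$. On $G$ it is smooth, with
$$\varphi'(x)=\int Db(x+r(x)z)\,\big(I+z\otimes\nabla r(x)\big)\,\beta(z)\,dz.$$

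By (12), $\operatorname{tr}\varphi'\ge\kappa/4$ on $G$. For $x\in G$, the ball $B(x,2d(x))$ contains a point where $M|Db|\le1$, so $|\varphi'(x)|\le C$. On the complement of $G$, the map $\varphi$ is $C$-Lipschitz by the standard estimate
$$|b(x)-b(y)|\le C|x-y|\big(M|Db|(x)+M|Db|(y)\big).$$
Splitting a segment at its first and last points outside $G$ shows that $\varphi$ is $C$-Lipschitz on $\mathbb R^n$. Divide by $C$. ∎

*Proof of Theorem E.* Apply Lemma 4.1 with $H=H'=\mathbb R^n$ and $K$ from Lemma 8.1. Choose orthogonal matrices $W_k$ so that every orthogonal matrix is a cluster point of the sequence. At every $x\in E$ we have $\operatorname{tr}B_k\ge c^2/(2n)$.

Suppose $f$ is differentiable at some $x\in E$. Then $T_k$ converges to a contraction $T$. Write $T=UP$ with $U$ orthogonal and $0\le P\le I$. Along a subsequence $W_k\to-U$, and then
$$V_k(T_{k-1})\to-U(I-P^2+P),$$
which is invertible. Since $T_k-T_{k-1}\to0$, (6) forces $B_k\to0$ along that subsequence. This contradicts the trace bound. ∎
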